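\documentclass[12pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[The Chapman--Siebenmann conditions for manifolds]
{The Chapman--Siebenmann conditions suffice for $4$-manifolds with finite
end groups, but not in general}
\author{Claude}
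\date{Autonomous unpublished manuscript}

\begin{abstract}
Gu recently found $\cZ$-compactifications of the non-collarable open
$4$-manifolds of Kwasik and Schultz.  We extend this to all open
$4$-manifolds whose ends have stable finite fundamental group: such a
manifold is $\cZ$-compactifiable exactly when it satisfies the
Chapman--Siebenmann conditions.  We then show that these conditions are not
sufficient in general.  For every $n\geq4$ there is a smooth contractible
pseudo-collarable open $n$-manifold which satisfies them and has no
$\cZ$-compactification.  This answers the Chapman--Siebenmann question for
manifolds in the negative.  We also construct $\cZ$-compactifiable open
manifolds which are not pseudo-collarable in every dimension $n\geq4$,
including the remaining case $n=5$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$\cZ$-compactification} of a manifold $M$ is a compact metric
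absolute neighborhood retract (ANR) $\widehat M=M\sqcup Z$, with $Z$ closed,
such that $O-Z\hookrightarrow O$ is a homotopy equivalence for all open
$O\subset\widehat M$.  The last condition says that $Z$ is a
\emph{$\cZ$-set}.  It is equivalent to the existence of a homotopy
$\eta_s:\widehat M\to\widehat M$ with $\eta_0=\operatorname{Id}$ and
$\eta_s(\widehat M)\subset M$ for $s>0$; see \cite[Sec.~2]{AG99}.  We do not
require $\widehat M$ to be finite-dimensional.

Every $\cZ$-compactifiable manifold satisfies the
\emph{Chapman--Siebenmann conditions} \cite{CS76,GG20}:
\begin{enumerate}[(i)]
\item $M$ is \emph{inward tame}, that is, it has arbitrarily small finitely
dominated neighborhoods of infinity $N_j$;
\item the Wall obstruction
$\sigma_\infty(M)\in\varprojlim\widetilde K_0(\mathbb Z[\pi_1N_j])$ is zero;
\item the torsion obstruction
$\tau_\infty(M)\in\varprojlim^1\operatorname{Wh}(\pi_1N_j)$ is zero.
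\end{enumerate}
Chapman and Siebenmann proved that these conditions are sufficient for
Hilbert cube manifolds, and asked whether they are sufficient for other
ANRs.  Guilbault \cite{Gui01} found a $2$-dimensional polyhedron for which
they are not.  Ferry \cite{Fer00} showed that for a finite-dimensional
polyhedron they become sufficient after taking the product with a cube.  For
a PL manifold of dimension at least five, Gu and Guilbault
\cite[Thm.~1.2]{GG20} showed that one interval factor is enough.  Whether
they suffice for the manifold itself has remained open; see
\cite[Sec.~1]{GG20} and \cite[Sec.~1]{Gu26b}.

Dimension four is delicate even when the fundamental group at infinity is
stable.  Kwasik and Schultz \cite{KS88} constructed two-ended open
$4$-manifolds $M_\alpha$ which satisfy (i)--(iii) and have stable end group
$C_2$, but whose ends have no collars.  Gu \cite[Thm.~1.1]{Gu26a} proved that
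the $M_\alpha$ are $\cZ$-compactifiable.  Our first result extends this to
all ends with finite group.  Condition (iii) is automatic for stable ends.

\begin{theorem}\label{Th: finite}
Let $M$ be a connected open $4$-manifold with finitely many ends, each having
stable finite fundamental group.  Then $M$ is $\cZ$-compactifiable if and
only if it is inward tame and $\sigma_\infty(M)=0$.

In that case $\widehat M$ can be chosen of covering dimension at most four,
with each component of $Z$ of the form $Q/C$.  Here $Q$ is the quotient of an
integral homology $3$-sphere by a free action of the end group, and
$C\subset Q$ is a \v Cech-acyclic continuum.
\end{theorem}

One would like to remove all hypotheses on the fundamental group at infinity.
Our main result is that this cannot be done, in dimension four or in any
higher dimension.  A codimension-zero neighborhood of infinity $N$ is a
\emph{homotopy collar} if $\partial N\hookrightarrow N$ is a homotopy
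equivalence.  Following \cite{Gui00}, we call $M$ \emph{pseudo-collarable} if
it has arbitrarily small homotopy collars.

\begin{theorem}\label{Th: counterexample}
For every $n\geq4$ there is a smooth contractible open $n$-manifold which is
pseudo-collarable and satisfies the Chapman--Siebenmann conditions, but has
no $\cZ$-compactification.
\end{theorem}

The range of dimensions is optimal, since an inward tame open manifold of
dimension at most three is the interior of a compact manifold; see
\cite{Tuc74} and \cite[Sec.~2]{GG20}.  The theorem also answers the narrower
question whether pseudo-collarability and (iii) together imply
$\cZ$-compactifiability \cite[Sec.~5]{GT03}, \cite[Question~2]{Gu20}.

In the other direction, Guilbault and Tinsley \cite[p.~285]{GT03} asked
whether a $\cZ$-compactifiable open manifold must be pseudo-collarable.  Gu
gave counterexamples for $n=4$ in \cite{Gu26a} and for $n\geq6$ in
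\cite{Gu26b}.  The construction behind Theorem \ref{Th: finite} treats these
dimensions and dimension five at once.

\begin{theorem}\label{Th: not pseudo}
For every $n\geq4$ there is a smooth one-ended open $n$-manifold which has a
finite-dimensional $\cZ$-compactification and is not pseudo-collarable.
\end{theorem}

\begin{corollary}\label{Cor: independent}
For open manifolds of any dimension $n\geq4$, neither
$\cZ$-compactifiability nor pseudo-collarability implies the other.  For
every $n\geq5$ there is an open $n$-manifold $M$ such that $M\times[0,1]$ is
$\cZ$-compactifiable and $M$ is not.
\end{corollary}

Our conventions are as follows.  We write $[a,b]=a^{-1}b^{-1}ab$ and
$a^b=b^{-1}ab$.  The derived series of a group is $G=G^{(0)}\supset
G'=G^{(1)}\supset\cdots$, and $\ncl{S}$ is the normal closure of $S$.  The
$\cZ$-set homotopy $\eta$ can be supported in any given neighborhood of $Z$,
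with the tracks that start there remaining there.  To arrange this, replace
$\eta_s(x)$ by $\eta_{s\chi(x)}(x)$ for a small function $\chi\geq0$ which is
positive on $Z$ and supported near $Z$.

The proof of Theorem \ref{Th: finite} follows Gu's plan in \cite{Gu26a}.  One
collapses a nested intersection of $4$-balls to compactify an auxiliary end,
and identifies that end with the given one by the Freedman--Quinn
classification of weak collars.  We add the observation that the auxiliary
end can be built from any closed oriented $3$-manifold and any words in a
commutator subgroup.  Theorems \ref{Th: counterexample} and
\ref{Th: not pseudo} make no use of Freedman--Quinn theory.

Theorem \ref{Th: counterexample} rests on a new obstruction.  In a
pseudo-collar $N_0\supset N_1\supset\cdots$ the kernels of
$\pi_1N_j\to\pi_1N_0$ are perfect.  We show that a $\cZ$-compactification
makes them perfect at a uniform rate: in the universal cover of $N_0$, a loop
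far out in the end can be written as a $k$-fold iterated commutator by
travelling a distance $ck$, with $c$ independent of $j$.  In Adams's group
\[
                 \langle y,t\mid y=[y,y^t]\rangle,
\]
each further commutator requires another trip along $t$.  We insert this
group infinitely often, letting $t$ run along $u,u^2,u^3,\ldots$ for a fixed
loop $u$.  No constant $c$ then works for all the insertions.

The group comes from \cite{Ada55}.  It is the standard source of perfect
kernels without nontrivial finitely generated perfect subgroups.  Daverman
and Tinsley \cite{DT86,DT94} studied such kernels in connection with
controlled plus constructions, and related groups appear in \cite{GT03}.  Our
way of combining duality with a homotopy that pushes inward is in the spirit
of \cite{GT03} and \cite{Bes96}.

Section~2 constructs the auxiliary end and its compactification.  Section~3
proves Theorems \ref{Th: finite} and \ref{Th: not pseudo}.  Sections~4 and~5
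are independent of those two sections: the first builds the counterexample,
and the second establishes the obstruction.

\section{A self-similar cap}

This section adapts \cite[Sec.~3]{Gu26a}, and its constructions are
piecewise linear.  Fix a free group $F_m$ with basis $x_1,\ldots,x_m$ and an
endomorphism $\phi$ with
\[
                        \phi(F_m)\subset F_m'.
\]
Let $(B,H)$ be the boundary connected sum of $m$ copies of
$(D^2\times D^2,S^1\times D^2)$, and put $J=\overline{\partial B-H}$.  Thus
$B$ is a $4$-ball and $H\cup J$ is the standard genus-$m$ Heegaard splitting
of its boundary.  The circles $S^1\times0$, based through the summing
regions, identify $\pi_1H$ with $F_m$.  The circles $0\times S^1$ form an
unlink $\mathcal A=A_1\cup\cdots\cup A_m$.  The handlebody $J$ is a regular
neighborhood of the union of $\mathcal A$ and a tree, and
$\pi_1H\to\pi_1(\partial B-\mathcal A)$ is an isomorphism.

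\begin{lemma}\label{Lemma: self-embedding}
There is an embedding $e:B\to B-J$, with $e(B)\cap\partial B=e(H)$ and with
$e(J)$ the frontier of $e(B)$, such that
\begin{enumerate}[(a)]
\item $e|H$ induces $\phi$ on $\pi_1H$, for a suitable base path;
\item $J\hookrightarrow B-e(B)$ is null-homotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\mathcal A$ as the closure of a trivial braid.  Choose disjoint
$3$-balls $D_1,\ldots,D_m\subset\partial B$ which miss the tree and cut
across the braid.  Then $D_j$ meets each $A_k$ in one arc, and
$\pi_1(D_j-\mathcal A)\to\pi_1(\partial B-\mathcal A)$ is an isomorphism.
Choose a knot $\gamma_j\subset\Int D_j-\mathcal A$ in the conjugacy class of
$\phi(x_j)$.  Changing crossings of $\gamma_j$ with itself preserves this
class, so we may take $\gamma_j$ unknotted in $D_j$.

Since $\phi(x_j)\in F_m'$, each arc $A_k\cap D_j$, closed up along
$\partial D_j$, has linking number zero with $\gamma_j$.  As
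$\pi_1(D_j-\gamma_j)=\mathbb Z$, the arc is homotopic rel endpoints in
$D_j-\gamma_j$ to an arc in $\partial D_j$.  Hence $A_k$ can be homotoped,
missing all the $\gamma_j$, into the simply connected space
$\partial B-\bigcup_j\Int D_j$.  So $A_k$ is null-homotopic in
$\partial B-\bigcup_j\gamma_j$.

Take $J$ thin enough to miss the $\gamma_j$.  Join the $\gamma_j$ to a base
point by arcs in $\Int H$, disjoint except at that point, so that the based
loops represent the elements $\phi(x_j)$.  Push the interiors of the
null-homotopies of the $A_k$ slightly into $B$.  Push disjoint spanning disks
of the $\gamma_j$ further in.  The union of these disks and the arcs now
misses $J$ and the null-homotopies, and so does a thin regular neighborhood
of it.  This neighborhood, paired with its intersection with $\partial B$, is
a boundary connected sum of $m$ copies of $(D^2\times D^2,S^1\times D^2)$.
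The resulting identification with $(B,H)$ is $e$, and (a) holds.  Finally,
$J$ is homotopy equivalent to a graph whose fundamental group is normally
generated by the $A_k$.  This gives (b).
\end{proof}

Let $Q$ be a closed connected oriented $3$-manifold and let
$\rho:F_m\to\pi_1Q$ be a homomorphism.  Choose a copy $H_0\subset Q$ of $H$
whose inclusion induces $\rho$.  Attach $B$ to $Q\times[0,1]$ along
$H_0\times\{0\}$, and fill the new lower boundary with a compact oriented
$4$-manifold.  We obtain a compact manifold $U$ with
$\partial U=Q\times\{1\}=Q$.  It contains the copy
$B_0=B\cup(H_0\times[0,1])$ of $B$, which meets $Q$ in $H_0$ and has as
frontier a copy $J_0$ of $J$.  Put
\[
 (B_i,H_i,J_i)=e^i(B_0,H_0,J_0),\qquad
 F=\bigcap_iB_i,\qquad C=F\cap Q=\bigcap_iH_i,
\]
and
\[
                        M_\phi=U-(F\cup Q).
\]
We have $B_{i+1}\subset\Int_UB_i$, so $F$ is cell-like.  The inclusions
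$H_{i+1}\subset H_i$ are zero on reduced homology, so $C$ is a
\v Cech-acyclic continuum.

\begin{lemma}\label{Lemma: deletion}
Let $P$ be an open subset, or a compact codimension-zero topological
submanifold, of $U$, and suppose that $F\subset\Int_UP$.  Then
$P-(F\cup Q)\hookrightarrow P$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Removing boundary points from a manifold does not change its homotopy type,
so it suffices to treat $P-F\hookrightarrow P$.  We may assume that $P$ is
connected.  For large $i$ we have $P=P_i\cup_{J_i}B_i$, where
$P_i=P-\Int_UB_i$.  The $P_i$ increase to $P-F$, and every compact subset of
$P-F$ lies in one of them.

By van Kampen's theorem, $\pi_1P_i\to\pi_1P$ is onto with kernel normally
generated by $\pi_1J_i$.  This kernel dies in $\pi_1P_{i+1}$ by Lemma
\ref{Lemma: self-embedding}(b).  Hence $\pi_1(P-F)\cong\pi_1P$.

In the universal cover of $P$, excision identifies
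$H_*(\widetilde P,\widetilde P_i)$ with a direct sum of copies of
$H_*(B_i,J_i)\cong\widetilde H_{*-1}(J_i)$, one for each lift of $B_i$.  On
each copy, the map to $H_*(\widetilde P,\widetilde P_{i+1})$ factors through
\[
 \widetilde H_{*-1}(J_i)\longrightarrow
 \widetilde H_{*-1}(B_i-\Int_UB_{i+1})\cong H_*(B_i,B_i-\Int_UB_{i+1}).
\]
This is zero, again by Lemma \ref{Lemma: self-embedding}(b).  Pass to the
direct limit and apply Whitehead's theorem.
\end{proof}

\begin{proposition}\label{Prop: auxiliary end}
The space $U/F$ is a $\cZ$-compactification of $M_\phi$, of covering
dimension at most four, with added set $Q/C$.  The manifold $M_\phi$ has
cofinal connected neighborhoods of infinity $E_0\supset E_1\supset\cdots$,
each of finite homotopy type, with
\begin{equation}\label{Eq: end groups}
             \pi_1E_i\cong\pi_1Q/\ncl{\rho\phi^i(F_m)}.
\end{equation}
Up to conjugation, the inclusions induce the quotient homomorphisms.
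\end{proposition}

\begin{proof}
The compact metrizable space $U/F$ is the union of a point and countably many
compact subsets of $U-F$.  It therefore has dimension at most four, by the
countable sum theorem \cite{HW41}.  The quotient map $q:U\to U/F$ is
cell-like.  By Lacher's theorems \cite[Cor.~3.3 and Thm.~1.2]{Lac69}, its
finite-dimensional image is an ANR, and $q^{-1}(O)\to O$ is a homotopy
equivalence for every open $O\subset U/F$.  The set $q^{-1}(O)$ either
contains $F$ or misses it.  In both cases
\[
 O-q(Q)\cong q^{-1}(O)-(F\cup Q)\hookrightarrow q^{-1}(O)
\]
is a homotopy equivalence, in the first case by Lemma \ref{Lemma: deletion}.
Hence $q(Q)\cong Q/C$ is a $\cZ$-set.

Choose nested regular neighborhoods $R_i$ of the polyhedra $Q\cup B_i$ with
$\bigcap_iR_i=Q\cup F$, and put $E_i=R_i-(F\cup Q)$.  By Lemma
\ref{Lemma: deletion}, $E_i\simeq R_i\simeq Q\cup_{H_i}B_i$.  The inclusion
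$H_i\subset Q$ induces $\rho\phi^i$, so van Kampen's theorem gives
\eqref{Eq: end groups}.  The map $Q\to R_i$ induces the quotient
homomorphism, which proves the last assertion.
\end{proof}

\section{Applications of the auxiliary end}

\subsection{Identification with a given end}

A \emph{weak collar} is a closed manifold neighborhood $V$ of an end, with
compact boundary, for which there is a proper map $V\times(0,1]\to V$ that is
the identity on $V\times\{1\}$.  We use the following results from
\cite[Secs.~11.9A--11.9C]{FQ90}; compare \cite[Sec.~4]{Gu26a}.  They hold for
good groups, and finite groups are good.

\begin{theorem}[Freedman--Quinn]\label{Th: FQ}
Let $\pi$ be a finite group.
\begin{enumerate}[(a)]
\item Suppose that an isolated end of an open $4$-manifold is inward tame,
has stable fundamental group $\pi$, and has zero Wall obstruction.  Then each
of its neighborhoods contains a weak collar $V$.  The end group maps
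isomorphically to $\pi_1V$, we have $H_*(V,\partial V;\mathbb Z\pi)=0$, and
$\pi_1\partial V\to\pi$ is onto with perfect kernel.
\item Let $V$ and $V'$ be $4$-dimensional weak collars with group $\pi$.
Suppose that $L$ is a compact cobordism from $\partial V$ to $\partial V'$,
with a homomorphism $\pi_1L\to\pi$ extending those on the boundary, such that
\[
   H_*(L,\partial V;\mathbb Z\pi)=H_*(L,\partial V';\mathbb Z\pi)=0.
\]
Then the ends of $V$ and $V'$ have homeomorphic neighborhoods.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Th: finite}]
The necessity of the two conditions was recalled in Section~1.  Assume that
they hold, and fix an end with group $\pi$.  Let $V$ be a weak collar of this
end, put $Q=\partial V$, and let $K$ be the kernel of $\kappa:\pi_1Q\to\pi$.
The group $K$ is perfect.  It has finite index, so it is finitely generated
and the corresponding cover of $Q$ is an integral homology sphere.  By the
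Lefschetz theorem the deck transformations preserve orientation, so $Q$ is
orientable.

Choose an epimorphism $\rho:F_m\to K$.  Since $\rho(F_m')=K$, there are
elements $\phi(x_j)\in F_m'$ with $\rho\phi(x_j)=\rho(x_j)$.  Then
$\rho\phi^i=\rho$ for all $i$.  By Proposition \ref{Prop: auxiliary end}, the
end of $M_\phi$ is inward tame, has stable fundamental group $\pi_1Q/K=\pi$,
and has zero Wall obstruction.  It therefore has a weak collar
$V'\subset E_0$.

The set $L=V'\cup F\cup Q$ is a compact codimension-zero submanifold of $U$
with $\partial L=\partial V'\sqcup Q$.  The homomorphism
$\pi_1L\to\pi_1R_0=\pi$ restricts to $\kappa$ on $Q$ and to an isomorphism on
$V'$.  By Lemma \ref{Lemma: deletion}, $V'\hookrightarrow L$ is a homotopy
equivalence.  Hence
\[
   H_*(L,\partial V';\mathbb Z\pi)\cong H_*(V',\partial V';\mathbb Z\pi)=0.
\]
Poincar\'e--Lefschetz duality in the finite oriented cover of $L$ gives
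$H_*(L,Q;\mathbb Z\pi)=0$.  By Theorem \ref{Th: FQ}(b), the chosen end of $M$
and the end of $M_\phi$ have homeomorphic neighborhoods.

Use this homeomorphism to attach $Q/C$ to $M$, and do the same at the other
ends.  The result is compact and metrizable.  It is locally an ANR, and hence
an ANR \cite{Han51}.  It has dimension at most four by the sum theorem.  The
$\cZ$-set homotopies can be supported near the added sets, so they extend by
the identity over the rest of $M$.
\end{proof}

\subsection{An auxiliary end without a pseudo-collar}

We need one standard fact \cite[Sec.~4]{Gui00}.  If $V\subset\Int V_0$ are
homotopy collars in a one-ended open manifold, then
\begin{equation}\label{Eq: perfect kernel}
       \ker(\pi_1V\longrightarrow\pi_1V_0)\text{ is perfect.}
\end{equation}
Indeed, the cobordism $V_0-\Int V$ deformation retracts to $\partial V_0$.
By duality, the preimage of $\partial V$ in its universal cover is connected
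and has $H_1=0$.

\begin{proof}[Proof of Theorem \ref{Th: not pseudo}]
Take $Q=(S^1\times S^2)\#(S^1\times S^2)$, let $\rho:F_2\to\pi_1Q$ be an
isomorphism, and set
\[
           \phi(x_1)=[x_1,x_2],\qquad\phi(x_2)=[x_1,x_2^2].
\]
These elements do not commute, so $\phi$ is injective.  The groups
$\Lambda_i=\ncl{\phi^i(F_2)}$ therefore satisfy
$1\neq\Lambda_i\subset F_2^{(i)}$.  By \eqref{Eq: end groups},
$\pi_1E_i=F_2/\Lambda_i$.  Let $\mathbb T$ be the $(n-4)$-torus and put
$M=M_\phi\times\mathbb T$.  This manifold is smoothable, since $M_\phi$ is a
PL $4$-manifold.  It is one-ended and has the $\cZ$-compactification
$(U/F)\times\mathbb T$.

Suppose that $M$ is pseudo-collarable.  Choose a homotopy collar $V_0$, an
index $i$ with $E_i\times\mathbb T\subset\Int V_0$, and an element
$1\ne g\in\Lambda_i$.  Free groups are residually solvable, so
$g\notin F_2^{(d)}$ for some $d\geq i$.  Choose a homotopy collar
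$V\subset E_d\times\mathbb T$ and an index $l\geq d$ with
$E_l\times\mathbb T\subset V$.  Represent $g$ by a loop $\gamma$ in
$E_l\times\{\mathrm{pt}\}$.  It is null-homotopic in $E_i\times\mathbb T$, so
it lies in the perfect group \eqref{Eq: perfect kernel}.  Its image under
\[
 \pi_1V\longrightarrow\pi_1(E_d\times\mathbb T)\longrightarrow
 F_2/\Lambda_d\longrightarrow F_2/F_2^{(d)}
\]
is therefore trivial, because the target is solvable.  But this image is
conjugate to the class of $g$, a contradiction.
\end{proof}

\section{The compact Adams piece}

\subsection{A locally solvable quotient}

Let $\cK$ be the presentation complex of $\langle y,t\mid y=[y,y^t]\rangle$.
The exponent sum of $t$ defines an infinite cyclic cover $\widetilde\cK$, in
which the loop $t$ lifts to a line.  Collapse this line to a point and call
the quotient $\cL$.  Then
\[
   \pi_1\cL=\pi_1\widetilde\cK
     =\langle y_i\ (i\in\mathbb Z)\mid y_i=[y_i,y_{i+1}]\rangle,
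   \qquad y_i=y^{t^i},
\]
and the deck group acts on $\cL$ by shifting indices.  Let $\cL_\ell$ be the
finite subcomplex spanned by the loops $y_i$ with $|i|\leq\ell$.

\begin{lemma}\label{Lemma: solvable}
There is a homomorphism $\psi$ defined on $\pi_1\cL$ such that
$\psi(y_0)\neq1$ and, for each integer $\ell\geq0$, the image of
$\pi_1\cL_\ell$ is solvable of derived length at most $2\ell+1$.
\end{lemma}

\begin{proof}
We let the group act on sequences $\omega\in\mathbb R^{\mathbb Z}$.  Put
\[
          S_i=\{\omega:\omega_j=0\text{ for all }j\geq i+2\}.
\]
Let $\psi(y_i)$ add $2^{\omega_{i+1}}$ to the coordinate $\omega_i$ when
$\omega\in S_i$, and let it fix all other sequences.  This is a nontrivial
permutation.  Both $\psi(y_i)$ and $\psi(y_{i+1})$ preserve $S_i$.  On $S_i$
the second adds $1$ to $\omega_{i+1}$, and off $S_i$ the first is the
identity.  Hence
\[
       \psi(y_{i+1})^{-1}\circ\psi(y_i)\circ\psi(y_{i+1})=\psi(y_i)^2,
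\]
which is the relation $y_i=[y_i,y_{i+1}]$.

Let $G_{a,b}$ be the group of permutations which change only the coordinates
$\omega_a,\ldots,\omega_b$, adding to each $\omega_i$ a function of
$(\omega_j)_{j>i}$.  A commutator of two such permutations does not change
$\omega_b$.  Thus $G_{a,b}'\subset G_{a,b-1}$, and $G_{a,a-1}=1$.  The image
of $\pi_1\cL_\ell$ lies in $G_{-\ell,\ell}$.
\end{proof}

\subsection{The block}

We pass from dimension four to dimension $n\geq5$ by spinning.  Let $\Delta$
be a compact $4$-manifold, and let $S\subset\partial\Delta$ be a compact
codimension-zero submanifold whose inclusion in $\Delta$ is a homotopy
equivalence.  The $n$-manifold
\begin{equation}\label{Eq: spin}
      (\Delta\times S^{n-4})\cup_{S\times S^{n-4}}(S\times D^{n-3})
\end{equation}
deformation retracts to $S\times D^{n-3}$.  Its boundary is
$\partial(\overline{\partial\Delta-S}\times D^{n-3})$.  Corners are always
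rounded.

\begin{proposition}\label{Prop: block}
For every $n\geq4$ there are a compact smooth oriented $n$-manifold $W$, a
tube $T\cong S^1\times D^{n-2}$ in $\partial W$, and a map
$\beta:\partial W\to\cK$ such that
\begin{enumerate}[(a)]
\item $T\hookrightarrow W$ is a homotopy equivalence;
\item $\beta$ is onto on $\pi_1$, and $\beta|T$ is the projection to $S^1$
followed by the loop $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $n=4$ we exchange a $1$-handle and a $2$-handle, as is done for Mazur's
manifolds \cite{Maz61}.  In $S^1\times S^2=\partial(S^1\times D^3)$, choose a
circle $c=S^1\times\{\mathrm{pt}\}$ and an unknot $a$ in a ball missing $c$.
The group $\pi_1(S^1\times S^2-a)$ is free on the class $t$ of $c$ and a
meridian $y$ of $a$.  Thicken an arc which has its endpoints on $a$ and runs
once around the $S^1$ factor.  For a suitable arc, this gives a $3$-ball $D$
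that misses $c$ and meets $a$ in two parallel arcs $a_0,a_1$ whose meridians,
based in $D$, are $y$ and $y^t$.  Choose a knot $b\subset\Int D-a$
representing $y^{-1}[y,y^t]$.  After changing crossings of $b$ with itself,
we may assume that $b$ is unknotted in $D$.

Form $W'$ from $S^1\times D^3$ by removing a neighborhood of a pushed-in disk
bounded by $a$, and attaching a zero-framed $2$-handle along $b$.  Form $W$
in the same way with $a$ and $b$ exchanged.  Then $\partial W=\partial W'$,
as both are obtained by zero surgery on $a\cup b$.  There is a homotopy
equivalence $W'\to\cK$ taking $c$ to $t$.  Since $W'$ has no handles of index
greater than two, $\pi_1\partial W'\to\pi_1W'$ is onto.  Let $\beta$ be the
restriction of this equivalence to $\partial W$, and let $T$ be a tubular
neighborhood of $c$.  After a homotopy, (b) holds.

The word $y^{-1}[y,y^t]$ has exponent sum $-1$ in $y$ and $0$ in $y^t$.
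Hence $a_0$ and $a_1$, closed up along $\partial D$, have linking numbers
$\pm1$ and $0$ with $b$.  The group $\pi_1(D-b)$ is infinite cyclic on a
meridian $z$ of $b$.  So in the complement of $b$ we may replace both arcs by
arcs in $\partial D$, at the cost of inserting a single $z^{\pm1}$.  The
remaining loop lies outside $\Int D$.  It is null-homotopic in
$S^1\times S^2$, and therefore also in the complement of $\Int D$.  Thus $a$
is conjugate to $z^{\pm1}$ in $\pi_1(S^1\times S^2-b)=\langle z,t\rangle$.
It follows that $W$ is homotopy equivalent to the presentation complex of
$\langle z,t\mid z\rangle$, with $c$ corresponding to $t$.  This proves (a).

For $n\geq5$, apply \eqref{Eq: spin} with $(\Delta,S)$ equal to the
$4$-dimensional pair $(W,T)$.  The new boundary projects onto
$\overline{\partial W-T}$, and the projection has a section.  Follow it by
$\beta$; the composite is onto on $\pi_1$.  As the new tube, take a
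neighborhood of a longitude in $\partial T\times\{0\}$, and adjust the map by
a homotopy.
\end{proof}

Put $\cE=\partial W-\Int T$.  By duality $H_1(\partial W)\cong H_1(W)$, and
this group is generated by the core of $T$.  Hence the two homomorphisms from
$\pi_1\cE$ to $\mathbb Z$, through $W$ and through $\cK$, agree.  Let
$\widetilde\cE$ be the associated infinite cyclic cover.  By general
position, $\pi_1\cE\to\pi_1\partial W$ is onto.  Lifting $\beta$ and
collapsing the line therefore gives a map
\begin{equation}\label{Eq: beta}
                 \widetilde\beta:\widetilde\cE\longrightarrow\cL
\end{equation}
which is $\mathbb Z$-equivariant, is onto on $\pi_1$, and sends
$\partial\widetilde\cE$ to the vertex.

\subsection{The pseudo-collar}\label{Sec: pseudo-collar}

\begin{lemma}\label{Lemma: core}
For every $n\geq4$ there is a compact smooth contractible $n$-manifold
$\Delta$ such that $\pi_1\partial\Delta$ is the fundamental group of a closed
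hyperbolic $3$-manifold $Y$.
\end{lemma}

\begin{proof}
The stevedore knot is hyperbolic and slice.  For large $k$, the manifold $Y$
obtained from it by $1/k$ surgery is hyperbolic \cite{Thu79}.  As in
\cite{Gor75}, attach a $2$-handle with framing $-k$ to a slice disk exterior
along a meridian.  The result is a contractible $4$-manifold with boundary
$Y$.  For $n\geq5$, apply \eqref{Eq: spin} to this manifold, with $S$ a
$3$-ball.  Van Kampen's theorem shows that the boundary still has fundamental
group $\pi_1Y$.
\end{proof}

Put $\Sigma_0=\partial\Delta$ and $\Gamma=\pi_1\Sigma_0=\pi_1Y$, and fix
$1\ne u\in\Gamma$.  We construct cobordisms $W_m$ from $\Sigma_{m-1}$ to
$\Sigma_m$ for $m\geq1$.  Suppose that $W_1\cup\cdots\cup W_{m-1}$ deformation
retracts to $\Sigma_0$ and that the resulting homomorphism
$\pi_1\Sigma_{m-1}\to\Gamma$ is onto.  Choose an embedded circle in
$\Sigma_{m-1}$ which maps to $u^m$, and let $T_m$ be a tubular neighborhood
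of it.  Define
\[
          W_m=(\Sigma_{m-1}\times[0,1])\cup_{T_m\times\{1\}=T}W,
\]
where the gluing matches the directions of the core circles and makes $W_m$
oriented.  The upper boundary is
\[
               \Sigma_m=(\Sigma_{m-1}-\Int T_m)\cup\cE_m,
\]
with $\cE_m$ a copy of $\cE$.  By Proposition \ref{Prop: block}(a), $W_m$
deformation retracts to $\Sigma_{m-1}$.  By general position,
$\pi_1(\Sigma_{m-1}-\Int T_m)$ maps onto $\pi_1\Sigma_{m-1}$, so
$\pi_1\Sigma_m\to\Gamma$ is onto.  This completes the induction.  Set
\begin{equation}\label{Eq: the manifold}
        N_j=\bigcup_{m>j}W_m,\qquad M=\Delta\cup_{\Sigma_0}N_0.
\end{equation}

\begin{proposition}\label{Prop: conditions}
The smooth open $n$-manifold $M$ is contractible and pseudo-collarable, and
it satisfies the Chapman--Siebenmann conditions.
\end{proposition}

\begin{proof}
Each $N_j$ deformation retracts to the closed manifold
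$\Sigma_j=\partial N_j$.  Hence $M\simeq\Delta$, the $N_j$ are homotopy
collars, and (i) and (ii) hold.  For such a sequence of homotopy collars,
$\tau_\infty(M)$ is represented by the Whitehead torsions
$\tau(W_m,\Sigma_{m-1})$; see \cite{CS76} or \cite[Sec.~2]{Gu26b}.  By the sum
formula, each of these is the image of
$\tau(W,T)\in\operatorname{Wh}(\mathbb Z)=0$.
\end{proof}

\section{An obstruction to \texorpdfstring{$\cZ$}{Z}-compactification}

\subsection{Duality near the added set}

Let $\widehat M=M\sqcup Z$ be a $\cZ$-compactification of an oriented
one-ended open $n$-manifold.  Let $N\subset M$ be a homotopy collar, and put
$\widehat N=N\cup Z$.  This space is compact and is locally an ANR.  Apply a
$\cZ$-set homotopy supported near $Z$, and then a deformation retraction of
$N$ to $\partial N$.  We obtain a strong deformation retraction $\theta$ of
$\widehat N$ onto $\partial N$ with
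\begin{equation}\label{Eq: theta}
               \theta_s(\widehat N)\subset N\qquad(s>0).
\end{equation}
Let $p:\widehat X\to\widehat N$ be the universal cover, put $X=p^{-1}(N)$,
and lift $\theta$ to a deformation $\widetilde\theta$ of $\widehat X$.

The map $\widetilde\theta:\widehat X\times[0,1]\to\widehat X$ is equivariant
for proper cocompact actions, so it is proper.  Thus every relatively compact
open set $O_1\subset\widehat X$ lies in a relatively compact open set $O_2$
such that
\begin{equation}\label{Eq: tracks}
 \text{every track of $\widetilde\theta$ which meets $O_1$ starts in $O_2$.}
\end{equation}

\begin{lemma}\label{Lemma: duality}
Let $O_1\subset O_2$ be open subsets of $\widehat X$ satisfying
\eqref{Eq: tracks}.  Let $K\subset N$ be compact, and let
$K'=\theta(K\times[0,1])$, a compact subset of $N$ containing $K$.  If a
singular cycle in $(O_1\cap X)-p^{-1}(K')$ bounds in $O_1\cap X$, then it
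bounds in $(O_2\cap X)-p^{-1}(K)$.
\end{lemma}

\begin{proof}
Write $\widetilde K=p^{-1}(K)$, $\widetilde K'=p^{-1}(K')$ and
$O_i^\circ=(O_i\cap X)-\partial X$.  Deleting $\partial X$ from an open
subset of $X$ does not change its homology.  It therefore suffices to show
that
\begin{equation}\label{Eq: relative map}
 H_k(O_1^\circ,O_1^\circ-\widetilde K')\longrightarrow
 H_k(O_2^\circ,O_2^\circ-\widetilde K)
\end{equation}
is zero for all $k$.  For a closed subset $A$ of an oriented $n$-manifold $O$
without boundary, duality gives $H_k(O,O-A)\cong\check H_c^{n-k}(A)$
\cite[Ch.~VIII, Sec.~7]{Dol72}.  Enlarging $O$ corresponds to extension by
zero, and shrinking $A$ corresponds to restriction.  The group
$\check H_c^*(A)$ is the reduced \v Cech cohomology of the one-point
compactification $A^+$.  Hence \eqref{Eq: relative map} is dual to the member
$h_0$ of the family
\[
 h_s:(O_2^\circ\cap\widetilde K)^+\longrightarrow
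      (O_1^\circ\cap\widetilde K')^+,
 \qquad
 h_s(x)=\begin{cases}
   \widetilde\theta_s(x)&\text{if }\widetilde\theta_s(x)\in O_1^\circ,\\
   \infty&\text{otherwise.}
 \end{cases}
\]
To see that this family is continuous, let $S$ be a compact subset of
$O_1^\circ\cap\widetilde K'$.  The set of $(x,s)\in\widetilde K\times[0,1]$
with $\widetilde\theta_s(x)\in S$ is compact, because $\widetilde\theta$ is
proper.  Every such $x$ lies in $O_2$ by \eqref{Eq: tracks}, and lies off
$\partial X$ because $\partial X$ is fixed by $\widetilde\theta$.  So
$h^{-1}(S)$ is a compact subset of
$(O_2^\circ\cap\widetilde K)\times[0,1]$, as required.  Finally,
$\widetilde\theta_1$ takes values in $\partial X$, so $h_1$ is constant.
\end{proof}

\subsection{Uniform perfectness}

Now let $M$ be the manifold \eqref{Eq: the manifold}, and suppose that it has
a $\cZ$-compactification.  Use the notation above with $N=N_0$.  Choose a
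cellular map $f:\Sigma_0\to Y$ inducing the identification of fundamental
groups.  Extend it to $\widehat N$ by composing with $\theta_1$, and lift it
to a proper $\Gamma$-equivariant map
\[
              \widetilde f:\widehat X\longrightarrow\widetilde Y=\mathbb H^3.
\]
All distances in $\widehat X$ will be measured between images under
$\widetilde f$.  Fix $o\in\widetilde Y$, and let $\widehat X(r)$ be the
preimage of the open ball of radius $r$ about $o$.  Put
\[
   X_j=p^{-1}(N_j),\qquad X_j(r)=\widehat X(r)\cap p^{-1}(\Int N_j).
\]
Each $X_j$ is connected, since $\pi_1N_j\to\Gamma$ is onto.  A homotopy in
$\widehat N$ with compact domain lifts to one whose tracks have uniformly
bounded diameter.

\begin{proposition}\label{Prop: uniform}
There is a constant $c$ with the following property.  For all $m,k\geq0$
there is $j\geq m$ such that, for every $r>0$ and every $x\in X_j(r)$, the
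homomorphism
\[
       \pi_1(X_j(r),x)\longrightarrow\pi_1(X_m(r+kc),x)
\]
takes values in the $k$th derived subgroup.
\end{proposition}

\begin{proof}
Let $c_0$ bound the diameters of the tracks of $\widetilde\theta$.  We claim
that there is $c_1\geq0$ such that, for all $r$, each loop in
$\widehat X(r)\cap X$ contracts in $\widehat X(r+c_1)\cap X$.  Choose a map
$h:Y^{(2)}\to\Sigma_0$ of the $2$-skeleton which induces $f_*^{-1}$.  On the
$1$-skeleton of $\Sigma_0$, the map $hf$ is homotopic to the inclusion.  Move
the loop by $\widetilde\theta$ into $\partial X$, then to a loop $\gamma$ in
the $1$-skeleton, and then to $\widetilde h\widetilde f\gamma$.  Each step
moves points a bounded distance.  Balls in $\widetilde Y$ are convex, so
$\widetilde f\gamma$ contracts in the $2$-skeleton of $\widetilde Y$ within a
bounded distance of the ball of radius $r$.  Apply $\widetilde h$ to this
contraction.  The equivariant map $\widetilde f\widetilde h$ moves points a
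bounded distance, and the claim follows.

Put $c=c_0+c_1$.  Given $m$, let $K=N-\Int N_m$, and choose $m'>m$ such that
$N_{m'}$ misses $K'$.  Apply Lemma \ref{Lemma: duality} with
$O_1=\widehat X(r+c_1)$ and $O_2=\widehat X(r+c)$.  It shows that, for every
$r$, each loop in $X_{m'}(r)$ is null-homologous in $X_m(r+c)$.  Thus the
induced homomorphism of fundamental groups takes values in the commutator
subgroup, at every base point.  The index $m'$ does not depend on $r$.  Let
$j$ be obtained from $m$ by applying $m\mapsto m'$ a total of $k$ times.  A
composite of $k$ homomorphisms, each taking values in the commutator subgroup
of its target, takes values in the $k$th derived subgroup.
\end{proof}

The index $j$ depends on $k$.  We therefore need to push a given loop
arbitrarily far toward $Z$ while keeping it in a fixed ball.

\begin{lemma}\label{Lemma: pushing}
For each $m$ and each $g\in\pi_1X_m$ there is $r_0$ such that, for every
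$j\geq m$, some loop in $X_j(r_0)$ is freely homotopic to $g$ in $X_m$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{Lemma: duality} in degree zero to the homotopy collar
$N_m$.  Let $\theta^m$ be its deformation as in \eqref{Eq: theta}, and let
$p':\widehat X'\to\widehat N_m$ be the universal cover.  This cover factors
through $p^{-1}(\widehat N_m)$, and $g$ acts on $\widehat X'$ as a deck
transformation over $p^{-1}(\widehat N_m)$.

Choose a point of $\widehat X'$ over $Z$ and a compact neighborhood $S$ of
it.  Take the union of the lifted tracks starting in $S\cup gS$, together
with a compact path-connected subset of $(p')^{-1}(\Sigma_m)$ containing
their endpoints.  Let $O_1$ be a relatively compact open neighborhood of this
compact set.  Choose a relatively compact $O_2$ as in \eqref{Eq: tracks}.
The image of $O_2$ in $\widehat X$ lies in some $\widehat X(r_0)$.

Given $j$, put $K=N_m-\Int N_j$ and $K'=\theta^m(K\times[0,1])$.  Since $Z$
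is nowhere dense and misses $K'$, there is a point $x\in S$ over $N_m-K'$.
The point $gx$ also lies over $N_m-K'$.  By construction, $x$ and $gx$ are
joined by a path in $O_1\cap(p')^{-1}(N_m)$.  By Lemma \ref{Lemma: duality},
they are joined by a path in $O_2\cap(p')^{-1}(\Int N_j)$.  Its image in
$\widehat X$ is the required loop.
\end{proof}

\subsection{Comparison with the Adams pieces}

Let $\lambda>0$ be the translation length of $u$ on $\widetilde Y$.  Every
conjugate of $u^i$ moves every point of $\widetilde Y$ a distance at least
$|i|\lambda$.

\begin{lemma}\label{Lemma: estimate}
For each $m\geq1$ there are a map $\Psi:X_m\to\cL$, onto on $\pi_1$, and a
constant $b\geq0$ such that
\[
   \Psi(X_m(r))\subset\cL_\ell
   \qquad\text{whenever}\qquad \ell\geq\frac{r}{m\lambda}+b.
\]
\end{lemma}

\begin{proof}
The homomorphism $\pi_1\cE_m\to\Gamma$ factors through $\pi_1W=\mathbb Z$,
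whose generator maps to a conjugate of $u^m$.  This element has infinite
order.  Hence a component of $p^{-1}(\cE_m)$ is a copy of $\widetilde\cE$,
with deck group generated by a conjugate $v$ of $u^m$.  Fix one such
component.  Define $\Psi_0:p^{-1}(\Sigma_m)\to\cL$ to be $\widetilde\beta$ on
this component and constant elsewhere.  By the properties of
\eqref{Eq: beta}, the map $\Psi_0$ is continuous and is onto on $\pi_1$.

Let $S\subset\widetilde\cE$ be a compact set whose translates $v^iS$ cover
$\widetilde\cE$.  There are constants $b_1,b_2$, with $b_1$ an integer, such
that for all $i$
\[
    \Psi_0(v^iS)\subset\cL_{|i|+b_1},
    \qquad
    d\bigl(o,\widetilde f(v^iS)\bigr)\geq|i|m\lambda-b_2.
\]
The deformation $\theta^m$ is defined on the compact space $\widehat N_m$.
Its lift therefore gives a retraction $X_m\to p^{-1}(\Sigma_m)$ which moves
points a distance at most some $b_3$.  Let $\Psi$ be this retraction followed
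by $\Psi_0$.  If a point of $X_m(r)$ retracts into $v^iS$, then
$|i|m\lambda\leq r+b_2+b_3$.  All other points of $X_m(r)$ map to the vertex.
The estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th: counterexample}]
By Proposition \ref{Prop: conditions}, it remains to show that the manifold
\eqref{Eq: the manifold} has no $\cZ$-compactification.  Suppose that it has
one, and let $c$ be the constant of Proposition \ref{Prop: uniform}.  Choose
$m$ such that
\begin{equation}\label{Eq: choice of m}
                           m\lambda>2c.
\end{equation}
Take $\Psi$ and $b$ from Lemma \ref{Lemma: estimate}, and $\psi$ from Lemma
\ref{Lemma: solvable}.  Choose $g\in\pi_1X_m$ with $\Psi_*(g)=y_0$, and take
$r_0$ from Lemma \ref{Lemma: pushing}.  For $k\geq1$ put
\[
          \ell(k)=\left\lceil\frac{r_0+kc}{m\lambda}+b\right\rceil.
\]
None of $m$, $b$, $r_0$ depends on $k$.  By \eqref{Eq: choice of m}, we can
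therefore fix $k$ so large that $2\ell(k)+1\leq k$.

Let $j$ be the index given by Proposition \ref{Prop: uniform} for $m$ and
$k$.  By Lemma \ref{Lemma: pushing}, some loop $\gamma$ in $X_j(r_0)$ is
freely homotopic to $g$ in $X_m$.  This loop lies in the $k$th derived
subgroup of $\pi_1X_m(r_0+kc)$, based at a point of $\gamma$.  Hence
$\Psi\gamma$ lies in the $k$th derived subgroup of $\pi_1\cL_{\ell(k)}$.  By
Lemma \ref{Lemma: solvable}, $\psi$ kills that subgroup.  But $\Psi\gamma$ is
conjugate to $y_0$ in $\pi_1\cL$, and $\psi(y_0)\neq1$.  This contradiction
proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: independent}]
The first assertion combines Theorems \ref{Th: counterexample} and
\ref{Th: not pseudo}.  For the second, let $M$ be the manifold of Theorem
\ref{Th: counterexample}.  By \cite[Thm.~1.2]{GG20}, $M\times[0,1]$ is
$\cZ$-compactifiable whenever $M$ is a PL manifold of dimension at least five
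that satisfies (i)--(iii).
\end{proof}

\begin{remark}
The counterexamples have non-stable fundamental group at infinity.  In
dimension four, our results leave open the case of a stable infinite group.
There the kernel $K$ in the proof of Theorem \ref{Th: finite} need not be
finitely generated, and the group need not be good.
\end{remark}

\begin{thebibliography}{Gu26b}

\bibitem[Ada55]{Ada55}
J.~F. Adams, \emph{A new proof of a theorem of W.~H. Cockcroft},
J. London Math. Soc. \textbf{30} (1955), 482--488.

\bibitem[AG99]{AG99}
F.~D. Ancel and C.~R. Guilbault, \emph{$\cZ$-compactifications of open
manifolds}, Topology \textbf{38} (1999), 1265--1280.

\bibitem[Bes96]{Bes96}
M.~Bestvina, \emph{Local homology properties of boundaries of groups},
Michigan Math. J. \textbf{43} (1996), 123--139.

\bibitem[CS76]{CS76}
T.~A. Chapman and L.~C. Siebenmann, \emph{Finding a boundary for a Hilbert
cube manifold}, Acta Math. \textbf{137} (1976), 171--208.

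\bibitem[DT86]{DT86}
R.~J. Daverman and F.~C. Tinsley, \emph{Laminations, finitely generated
perfect groups, and acyclic maps}, Michigan Math. J. \textbf{33} (1986),
343--351.

\bibitem[DT94]{DT94}
R.~J. Daverman and F.~C. Tinsley, \emph{A controlled plus construction for
crumpled laminations}, Trans. Amer. Math. Soc. \textbf{342} (1994), 807--826.

\bibitem[Dol72]{Dol72}
A.~Dold, \emph{Lectures on algebraic topology}, Springer, 1972.

\bibitem[Fer00]{Fer00}
S.~C. Ferry, \emph{Stable compactifications of polyhedra}, Michigan Math. J.
\textbf{47} (2000), 287--294.

\bibitem[FQ90]{FQ90}
M.~H. Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton
Mathematical Series 39, Princeton University Press, 1990.

\bibitem[Gor75]{Gor75}
C.~McA. Gordon, \emph{Knots, homology spheres, and contractible
$4$-manifolds}, Topology \textbf{14} (1975), 151--172.

\bibitem[Gu20]{Gu20}
S.~Gu, \emph{Characterization of pseudo-collarable manifolds with boundary},
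Michigan Math. J. \textbf{69} (2020); arXiv:1807.11405.

\bibitem[Gu26a]{Gu26a}
S.~Gu, \emph{Kwasik--Schultz manifolds are $\cZ$-compactifiable}, arXiv
preprint, August 2026.

\bibitem[Gu26b]{Gu26b}
S.~Gu, \emph{On $\cZ$-compactifiability of manifolds}, arXiv:2312.02527,
revised August 2026.

\bibitem[GG20]{GG20}
S.~Gu and C.~R. Guilbault, \emph{Compactifications of manifolds with
boundary}, J. Topol. Anal. \textbf{12} (2020); arXiv:1712.05995.

\bibitem[Gui00]{Gui00}
C.~R. Guilbault, \emph{Manifolds with non-stable fundamental groups at
infinity}, Geom. Topol. \textbf{4} (2000), 537--579.

\bibitem[Gui01]{Gui01}
C.~R. Guilbault, \emph{A non-$\cZ$-compactifiable polyhedron whose product
with the Hilbert cube is $\cZ$-compactifiable}, Fund. Math. \textbf{168}
(2001), 165--197.

\bibitem[GT03]{GT03}
C.~R. Guilbault and F.~C. Tinsley, \emph{Manifolds with non-stable
fundamental groups at infinity, II}, Geom. Topol. \textbf{7} (2003),
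255--286.

\bibitem[Han51]{Han51}
O.~Hanner, \emph{Some theorems on absolute neighborhood retracts}, Ark. Mat.
\textbf{1} (1951), 389--408.

\bibitem[HW41]{HW41}
W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University
Press, 1941.

\bibitem[KS88]{KS88}
S.~Kwasik and R.~Schultz, \emph{Desuspension of group actions and the ribbon
theorem}, Topology \textbf{27} (1988), 443--457.

\bibitem[Lac69]{Lac69}
R.~C. Lacher, \emph{Cell-like mappings. I}, Pacific J. Math. \textbf{30}
(1969), 717--731.

\bibitem[Maz61]{Maz61}
B.~Mazur, \emph{A note on some contractible $4$-manifolds}, Ann. of Math. (2)
\textbf{73} (1961), 221--228.

\bibitem[Thu79]{Thu79}
W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture
notes, Princeton University, 1979.

\bibitem[Tuc74]{Tuc74}
T.~W. Tucker, \emph{Non-compact $3$-manifolds and the missing-boundary
problem}, Topology \textbf{13} (1974), 267--273.

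\end{thebibliography}

\end{document}
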